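\documentclass{amsart}
\usepackage[a4paper,centering,textwidth=145mm,textheight=220mm]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\qform}[1]{{\langle{#1}\rangle}}
\newcommand{\pform}[1]{{\langle\!\langle{#1}\rangle\!\rangle}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

\title[Pfister forms and $R$-equivalence]{Pfister forms and $R$-equivalence
in spinor groups and in type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

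\begin{document}

\begin{abstract}
A theorem of Rost computes the group of $R$-equivalence classes of the spinor
group of an Albert form, i.e., the reduced Whitehead group of a biquaternion
algebra, in Galois cohomology of degree~$4$. We prove an analogue in every
higher degree: if $q$ is an anisotropic tensor product of an $m$-fold Pfister
form and an Albert form over a field $F$ of characteristic not~$2$, then
$\Spin(q)(F)/R$ is isomorphic to the group of $(m+4)$-fold Pfister forms split
by $F(q)$. The case $m=1$ is used to determine the Whitehead group of every
simply connected group of Tits index $E_{7,1}^{66}$ with trivial Tits algebras.
It also yields a counterpart in type $E_7$ of Suslin's conjecture: a simply
connected group of type $E_7$ is never retract rational if it has index
$E_{7,1}^{66}$, or if its Tits algebra has index at least~$4$.
\end{abstract}

\maketitle

Let $G$ be an isotropic, simply connected, absolutely almost simple group over a
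field $F$, and let $G(F)^+$ be the subgroup generated by the rational points of
the unipotent radicals of its parabolic subgroups. The quotient
$W(F,G)=G(F)/G(F)^+$ is the Whitehead group of $G$. The Kneser--Tits problem is
concerned with its vanishing and, more generally, with its determination; see
Gille's survey~\cite{Gi}. Orthogonal involutions of degree~$12$ enter this
problem through Tits's classification~\cite{Ti}: the anisotropic ones with
trivial discriminant and trivial Clifford invariant provide the anisotropic
kernels of the groups of index $E_{7,1}^{66}$. Their structure is given by
Pfister's theorem~\cite{Pf} when the algebra is split, and by the work of
Garibaldi and Qu\'eguiner-Mathieu~\cite{GaQ} and of Qu\'eguiner-Mathieu and
Tignol~\cite{QT} in general. The Whitehead group is trivial for the neighboring
index $E_{8,2}^{66}$, by Parimala, Tignol and Weiss~\cite{PTW}. For
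$E_{7,1}^{66}$, \v{C}esnavi\v{c}ius~\cite{Ce} recently proved that it is trivial
over fields of cohomological dimension at most~$2$.

The model for a complete answer is found in dimension~$6$. If $\psi$ is an Albert
form of a biquaternion algebra $D$, then $\Spin(\psi)(F)/R=SK_1(D)$, and Rost
identified this group with the kernel of $H^4(F)\to H^4(F(\psi))$;
see~\cite{Me95} and~\cite[\S17]{KMRT}. Merkurjev~\cite{Me93} deduced that
$\Spin(\psi)$ is not rational when $D$ is a division algebra. This was a first
case of Suslin's conjecture on the generic nontriviality of $SK_1$, which he
later proved in full~\cite{Me19}. For an arbitrary form $q$, Chernousov and
Merkurjev~\cite{CM} expressed $\Spin(q)(F)/R$ through a $K$-cohomology group of
the quadric, and gave nonrational examples in each dimension $\geq6$.

Our main result, Theorem~\ref{main.thm}, computes this group for all the
anisotropic forms $q=\nu\otimes\psi$, where $\nu$ is an $m$-fold Pfister form and
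$\psi$ is an Albert form. It is isomorphic to the group of symbols in
$H^{m+4}(F)$ that vanish over $F(q)$. By Pfister's theorem, the case $m=1$ covers
all the anisotropic $12$-dimensional forms in $I^3F$. The construction of the
invariant and the passage to a subform with five entries are modeled on Rost's
treatment of the case $m=0$. As there is no biquaternion algebra behind $q$ when
$m\geq1$, the proofs of injectivity and surjectivity rest on Pfister forms alone.

As a consequence, Theorem~\ref{W.thm} determines $W(F,G)$ when $G$ has index
$E_{7,1}^{66}$ and trivial Tits algebras: it is the group of $5$-fold Pfister
forms split by the function field of the $12$-dimensional form attached to $G$.
It therefore vanishes when $F$ has $2$-cohomological dimension at most~$4$, and
Example~\ref{SK1.ex} shows that this bound is sharp. A second consequence is
Theorem~\ref{rat.thm}: \emph{every} simply connected group of index
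$E_{7,1}^{66}$ fails to be retract rational, and so does every simply connected
group of type $E_7$, isotropic or not, whose Tits algebra has index at least~$4$.

Two points are not settled here. We do not compute $W(F,G)$ when the Tits algebra
is not split, and we do not decide whether the whole kernel of
$H^{m+4}(F)\to H^{m+4}(F(q))$ consists of symbols when $m\geq1$.
\medbreak

All fields have characteristic different from~$2$, and quadratic forms are
nondegenerate. We write $D(\varphi)$ for the set of nonzero values of $\varphi$,
$\sim$ for Witt equivalence, and $\pform a$ for $\qform{1,-a}$. An Albert form is
a $6$-dimensional form of trivial discriminant. We let $H^n(F)=H^n(F,\mu_2)$, and
$e(\pi)\in H^n(F)$ denotes the symbol attached to an $n$-fold Pfister form $\pi$.
This symbol determines $\pi$ up to isometry~\cite{OVV}.

We refer to~\cite{EKM} for the following facts on a Pfister form $\pi$. The set
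$D(\pi)$ is the group of similarity factors of $\pi$. An anisotropic form that
becomes hyperbolic over $F(\pi)$ is a multiple of $\pi$. If $\pi$ is anisotropic
and becomes hyperbolic over $F(\varphi)$, then $\varphi$ is a subform of $a\pi$
for every $a\in D(\varphi)$.

For a connected linear algebraic group $G$, an element $g\in G(F)$ is
\emph{$R$-trivial} if there is $g(t)\in G(F(t))$, defined at $0$ and $1$, with
$g(0)=1$ and $g(1)=g$. These elements form a normal subgroup, with quotient
$G(F)/R$. If $G$ is retract rational, this quotient is trivial over every
extension of $F$; see~\cite{Gi}.

\section{Spinor groups}

Let $\varphi$ be an anisotropic form of dimension at least~$3$ over $F$, with
projective quadric $X$. We write $\cA(\varphi)=A_0(X,K_1)$ for the cokernel of
the tame symbol map
\[
  \bigoplus_{C\subset X}K_2F(C)\longrightarrow\bigoplus_{x\in X}F(x)^\times,
\]
where $C$ runs over the integral curves and $x$ over the closed points. This
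group is written additively. It carries a norm map
$N\colon\cA(\varphi)\to F^\times$, which becomes bijective over every field where
$\varphi$ is isotropic. Hence, if $E/F$ is finite and $\varphi_E$ is isotropic,
each $\lambda\in E^\times$ defines by push-forward an element
$\{E,\lambda\}\in\cA(\varphi)$, of norm $N_{E/F}(\lambda)$. These elements
generate $\cA(\varphi)$ and depend only on the isomorphism class of
$(E,\lambda)$. They are additive in $\lambda$, and satisfy
$\{E',z\}=\{E,N_{E'/E}(z)\}$ when $E'/E$ is finite. If $\varphi_0$ is a subform
of $\varphi$, the image of $\cA(\varphi_0)$ in $\cA(\varphi)$ is generated by the
$\{E,\lambda\}$ such that $\varphi_0$ is isotropic over $E$.

We use two results of Rost~\cite{Ro88} and Chernousov--Merkurjev~\cite{CM}. Let
$\Gamma^+(\varphi)$ be the group of $F$-points of the special Clifford group.
\begin{enumerate}
\item[(A)] There is a surjective homomorphism
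  $\omega\colon\Gamma^+(\varphi)\to\cA(\varphi)$ whose kernel is the group of
  $R$-trivial elements of $\Spin(\varphi)(F)$, and $N\circ\omega$ is the spinor
  norm. If $E$ is the even Clifford algebra of a binary subform and
  $\lambda\in E^\times$, then $\omega(\lambda)=\{E,\lambda\}$. In particular,
  $\Spin(\varphi)(F)/R\simeq\ker N$.
\item[(B)] If $\varphi$ is a Pfister neighbor, then $N$ is injective.
\end{enumerate}

An element $\{E,\lambda\}$ is called \emph{simple} if $[E:F]=2$. The quadratic
extensions over which $\varphi$ is isotropic are the even Clifford algebras of
its binary subforms. Therefore, every product of two values of $\varphi$ is the
norm of a simple element. Moreover, for $a\in F^\times$ the simple element
$\{E,a\}=\omega(a)$ does not depend on $E$.

We also need a classical identity. Let $E_1$, $E_2$ be nonisomorphic quadratic
extensions of $F$, and let $\lambda_i\in E_i^\times$ have the same norm. The
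traces of $\lambda_1$ and $\lambda_2$ are not both zero, so we may choose a sign
for which $a=\Tr\lambda_1\pm\Tr\lambda_2\neq0$. Then $z=\lambda_1\pm\lambda_2$
satisfies
\begin{equation}
  \label{eq:biquad}
  N_{E_1E_2/E_1}(z)=a\lambda_1\qquad\text{and}\qquad
  N_{E_1E_2/E_2}(z)=\pm a\lambda_2.
\end{equation}

\begin{lem}
\label{simple.lem}
\begin{enumerate}
\item[(i)] Simple elements of $\cA(\varphi)$ with the same norm are equal.
\item[(ii)] If $\varphi$ is a neighbor of a Pfister form $\pi$, then every
  element of $\cA(\varphi)$ is simple, and the image of $N$ is $D(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider $\{E_1,\lambda_1\}$ and $\{E_2,\lambda_2\}$. If $E_1=E_2$, then
$\lambda_1/\lambda_2=y/\overline y$ for some $y$, and
$\{E_1,y\}=\{E_1,\overline y\}$. This settles the case where the fields are
isomorphic, and shows that $\omega(-1)=0$. Otherwise, \eqref{eq:biquad} yields
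$\{E_1,a\lambda_1\}=\{E_2,\pm a\lambda_2\}$, and we subtract $\omega(a)$.

(ii) By (A), each norm is a product of an even number of values of $\varphi$,
hence lies in $D(\pi)$. Conversely, each element of $D(\pi)$ is a norm from a
quadratic extension over which $\pi$, hence also $\varphi$, is isotropic. It is
thus the norm of a simple element, and (B) completes the proof.
\end{proof}

Fix now an $m$-fold Pfister form $\nu$, with $m\geq0$, and write
\[
  [a_1,\ldots,a_r]=\nu\otimes\qform{a_1,\ldots,a_r}.
\]
Multiplying an entry by an element of $D(\nu)$ does not change the isometry
class. This leads to the following rule, valid over any extension of $F$. If
$r\geq2$ and $[a_1,\ldots,a_r]$ represents $c\neq0$, it can be rewritten with $c$
as an entry. If $r\geq3$ and it is isotropic, it can be rewritten with $1$ and
$-1$ as entries. In both cases we may keep the square class of the product of the
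entries. Indeed, if $\nu$ is anisotropic and the value in question is
$\sum a_i\nu(x_i)$, we replace $a_i$ by $a_i\nu(x_i)$ whenever $x_i\neq0$,
rediagonalize $\qform{a_1,\ldots,a_r}$, and rescale one of the remaining entries.
If $\nu$ is hyperbolic, there is nothing to prove.

\begin{lem}
\label{dec.lem}
Let $\varphi=[b]\perp\varphi_0$ be anisotropic, where
$\varphi_0=[a_1,\ldots,a_r]$ and $r\geq3$. Every element of $\cA(\varphi)$ can be
written as $\xi_0+\{F(\sqrt{-bf}),\lambda\}$, where $f\in D(\varphi_0)$ and
$\xi_0$ is in the image of $\cA(\varphi_0)$.
\end{lem}

\begin{proof}
Over any field where $\varphi$ is isotropic, its Witt index is at least $2^m$, so
the subform $\varphi_1=\qform b\perp\varphi_0$ is isotropic too. Hence
$\cA(\varphi_1)\to\cA(\varphi)$ is onto, and it suffices to consider $\omega(g)$
for $g\in\Gamma^+(\varphi_1)$. Let $w$ span $\qform b$, and let $w'$ be its image
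under the rotation defined by $g$. If $w'=w$, then $g\in\Gamma^+(\varphi_0)$.
Otherwise, the reflection along $v=w'-w$ maps $w'$ to $w$. Choose a nonzero vector
$v_0$ in the space of $\varphi_0$ such that $v$ lies in the plane spanned by $w$
and $v_0$, and let $f=\varphi_0(v_0)$. The rotation defined by $v_0vg$ fixes $w$,
so $v_0vg\in\Gamma^+(\varphi_0)$. As $v_0v$ lies in the even Clifford algebra
$F(\sqrt{-bf})$ of that plane, the lemma follows from (A).
\end{proof}

\begin{prop}
\label{five.prop}
If $\varphi=[a_1,\ldots,a_5]$ is anisotropic, then $N$ is injective on
$\cA(\varphi)$.
\end{prop}

\begin{proof}
Write $\varphi=[b]\perp\varphi_4$ and let $\xi\in\cA(\varphi)$. By
Lemma~\ref{dec.lem} we have $\xi=\xi_4+\{F(\sqrt{-bf}),\lambda\}$, where
$f\in D(\varphi_4)$ and $\xi_4$ comes from $\cA(\varphi_4)$. Write
$\varphi_4\simeq[f]\perp\varphi_3$ with this same $f$, and apply the lemma again.
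We get
\[
  \xi=\xi_3+\{F(\sqrt{-ff'}),\lambda'\}+\{F(\sqrt{-bf}),\lambda\},
\]
where $f'\in D(\varphi_3)$ and $\xi_3$ comes from $\cA(\varphi_3)$. The last two
terms both come from the subform $\qform{b,f,f'}$. This subform and $\varphi_3$
are Pfister neighbors, so $\xi$ is a difference of two simple elements by
Lemma~\ref{simple.lem}(ii). If $N(\xi)=1$, these elements are equal by
Lemma~\ref{simple.lem}(i).
\end{proof}

For the rest of this section, $q=\nu\otimes\psi$ is anisotropic and $\psi$ is an
Albert form. Scaling $\psi$ changes neither $\Spin(q)$ nor $F(q)$, so we assume
\[
  q=[1]\perp q',\qquad q'=[c_1,\ldots,c_5],\qquad c_1\cdots c_5\in-F^{\times2}.
\]
Let $\cA'$ be the image of $\cA(q')$ in $\cA(q)$. It contains $\omega(F^\times)$.

If $E$ is an extension of $F$ over which $q$ is isotropic, then
$q_E\sim[b_1,b_2,b_3,b_1b_2b_3]$ for some $b_i\in E^\times$. Thus $q_E\sim c\pi$,
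where $\pi$ is an $(m+2)$-fold Pfister form determined by $q_E$, and
$c\in E^\times$ is determined modulo $D(\pi)$. We define
\[
  \delta(E)=(c)\cdot e(\pi)\in H^{m+3}(E).
\]
This class is compatible with extensions of $E$, and
\begin{equation}
  \label{eq:delta}
  \delta(E)=0\quad\text{if and only if}\quad q'_E\text{ is isotropic.}
\end{equation}
Indeed, if $\delta(E)=0$, then $q_E\sim\pi=[1,a,b,ab]$ for some $a$, $b$, hence
$q'_E\sim[a,b,ab]$. Conversely, if $q'_E$ is isotropic, then $q'_E\sim[a,b,ab]$
for some $a$, $b$, and we may take $c=1$.

\begin{prop}
\label{rho.prop}
There is a homomorphism $\rho\colon\cA(q)\to H^{m+4}(F)$ such that
\[
  \rho\{E,\lambda\}=\cores_{E/F}\bigl((\lambda)\cdot\delta(E)\bigr).
\]
Its kernel is $\cA'$, and its values are symbols.
\end{prop}

\begin{proof}
Let $C$ be the normalization of an integral curve on the quadric of $q$, and let
$y\in C$ be a closed point. Then $q$ is isotropic over $F(y)$, so
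$q_{F(y)}\simeq[1,-1,b_1,b_2,b_3,b_1b_2b_3]$. By Hensel's lemma, this isometry
lifts to the completion of $F(C)$ at $y$, with units as entries. Hence
$\delta(F(C))$ is unramified at $y$, with specialization $\delta(F(y))$. For $f$,
$g\in F(C)^\times$, the residue of $(f)\cdot(g)\cdot\delta(F(C))$ at $y$ is
therefore $(\partial_y\{f,g\})\cdot\delta(F(y))$. The corestrictions of these
residues add up to zero, by the reciprocity law on $C$~\cite{Ro96}. The formula
in the statement, applied to the residue fields of closed points, thus defines a
homomorphism on $\cA(q)$. It then holds for all $\{E,\lambda\}$ by the projection
formula, and $\rho(\cA')=0$ by~\eqref{eq:delta}.

By Lemma~\ref{dec.lem}, every $\xi\in\cA(q)$ is congruent modulo $\cA'$ to an
element $\{E,\lambda\}$ with $E=F(\sqrt{-b})$ and $b\in D(q')$. Write
\begin{equation}
  \label{eq:diag}
  q'\simeq[b,f_1,f_2,f_3,f_4]\qquad\text{with}\quad
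  bf_1f_2f_3f_4\in-F^{\times2},
\end{equation}
and define forms over $F$ by
\begin{equation}
  \label{eq:pi}
  \tau=[f_1f_2,f_1f_3,f_2f_3],\qquad \pi=[1]\perp\tau.
\end{equation}
Then $\pi$ is a Pfister form and $f_1\pi\simeq[f_1,f_2,f_3,f_1f_2f_3]$. Over $E$
the form $[1,b]$ is hyperbolic and $f_1f_2f_3f_4$ is a square, so
$q_E\sim f_1\pi_E$. Hence $\delta(E)=e(\pform{f_1}\otimes\pi)_E$, and
\begin{equation}
  \label{eq:rho}
  \rho(\xi)=e(\pform{n,f_1}\otimes\pi)\qquad\text{where $n=N_{E/F}(\lambda)$.}
\end{equation}
In particular, $\rho(\xi)$ is a symbol.

Suppose $\rho(\xi)=0$. If $\delta(E)=0$, then $\xi\in\cA'$ by~\eqref{eq:delta}.
Otherwise $\pform{f_1}\otimes\pi$ is anisotropic over $E$, and it represents $n$
over $F$. So $n$ is a norm from a quadratic extension $E'\not\simeq E$ over which
this form is hyperbolic. By~\eqref{eq:biquad}, there are $a\in F^\times$ and
$z\in(EE')^\times$ such that $\{E,\lambda\}=\{EE',z\}-\omega(a)$. Since
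$\delta(EE')=0$, we again have $\xi\in\cA'$.
\end{proof}

Let $\cP(q)$ denote the set of symbols in $H^{m+4}(F)$ that vanish over $F(q)$.
Its nonzero elements correspond bijectively to the isometry classes of
anisotropic $(m+4)$-fold Pfister forms that have a subform similar to $q$.

\begin{thm}
\label{main.thm}
Let $q$ be an anisotropic tensor product of an $m$-fold Pfister form and an
Albert form over $F$, with $m\geq0$. Then $\cP(q)$ is a subgroup of $H^{m+4}(F)$,
and $\rho\circ\omega$ induces an isomorphism
\[
  \Spin(q)(F)/R\;\xrightarrow{\ \sim\ }\;\cP(q).
\]
\end{thm}

\begin{proof}
By (A), we have to show that $\rho$ maps $\ker N$ bijectively onto $\cP(q)$. The
projection formula gives $\rho(\xi)_{F(q)}=(N(\xi))\cdot\delta(F(q))$ for all
$\xi$. Since the values of $\rho$ are symbols, it follows that
$\rho(\ker N)\subset\cP(q)$. If $N(\xi)=1$ and $\rho(\xi)=0$, then $\xi\in\cA'$
by Proposition~\ref{rho.prop}, hence $\xi=0$ by Proposition~\ref{five.prop}.

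For surjectivity, let $\Pi$ be an anisotropic $(m+4)$-fold Pfister form split by
$F(q)$. Since $q$ represents~$1$, it is a subform of $\Pi$. The group $D(\Pi)$
then contains $c_1\cdots c_5$, hence $-1$, so that $\Pi\simeq-\Pi$. We first find
a preimage of $e(\Pi)$ in $\cA(q)$, and then correct its norm.
\smallbreak

\emph{Step 1: $e(\Pi)$ is in the image of $\rho$.}
Choose any decomposition~\eqref{eq:diag}, and let $\pi$ be as in~\eqref{eq:pi}.
The form $\Pi$ contains the neighbor $[f_1,f_2,f_3]$ of $\pi$, so
$\Pi\simeq f_1\pi\perp\pi\otimes\mu$ for some $3$-dimensional form $\mu$. By Witt
cancellation, $[f_1f_2f_3]\perp\pi\otimes\mu$ represents $f_4$. There is
therefore $r\in D(\pi\otimes\mu)$ such that $[f_1f_2f_3,r]$ represents $f_4$. Let
$\Theta=\qform{1,f_1r}\otimes\pi$, an $(m+3)$-fold Pfister form. Then
$f_1\Theta\simeq f_1\pi\perp r\pi$ is a subform of $\Pi$, its orthogonal
complement $\Theta'$ is similar to $\Theta$, and
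\[
  f_1\Theta\simeq[f_1,f_2,f_3,f_4]\perp\chi
  \qquad\text{for some $\chi=[g_1,g_2,g_3,g_4]$.}
\]
Set $\varphi=[b]\perp-\chi$, so that $q'\sim\varphi\perp f_1\Theta$.

We claim that if $\varphi$ is isotropic over an extension $E$ of $F$, then so is
$q$, and $\delta(E)=e(\Theta)_E$. Write $\varphi_E\sim[a_1,a_2,a_3]$, and let
$\pi_1=[1,a_1,a_2,a_3]$. Then
\[
  q_E\sim\pi_1\perp f_1\Theta_E.
\]
The form $\pi_1$ lies in $I^{m+2}E$, has dimension $2^{m+2}$ and represents~$1$,
so it is a Pfister form. The forms $f_1\Theta_E$ and
$q'_E\perp-[a_1,a_2,a_3]$ are Witt equivalent and have the same dimension, hence
they are isometric. If $\Theta_E$ is anisotropic, it follows that $\Theta_E$ is a
multiple of $\pi_1$ and that $f_1\Theta_E\simeq-a_1\Theta_E$. Therefore
\[
  f_1\Theta_E\simeq-\pi_1\perp c\pi_1\qquad\text{for some $c\in E^\times$.}
\]
If $\Theta_E$ is hyperbolic, the same relation holds with $c=1$. In both cases
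$q_E\sim c\pi_1$, so $q_E$ is isotropic and
$\delta(E)=(c)\cdot e(\pi_1)=e(\Theta)_E$, as claimed.

In particular, $\varphi$ is anisotropic over $F$, so $b\notin D(\chi)$. On the
other hand, cancelling $[f_1,\ldots,f_4]$ from the inclusion $q'\subset\Pi$ shows
that $\chi\perp\Theta'$ represents $b$. Hence there exists
$s\in D(\Theta')\cap D(\varphi)$, and $\Pi\simeq f_1\Theta\perp s\Theta$. Let
$n=-sg_1$. Since $g_1\in f_1D(\Theta)$, we have $e(\Pi)=(n)\cdot e(\Theta)$. Now
$s$ and $-g_1$ are values of $\varphi$, so $n=N_{E/F}(\lambda)$ for some
quadratic extension $E$ over which $\varphi$ is isotropic. By the claim,
$\{E,\lambda\}$ is defined in $\cA(q)$, and
\[
  \rho\{E,\lambda\}=(n)\cdot e(\Theta)=e(\Pi).
\]
\smallbreak

\emph{Step 2: if $\rho(\xi)=e(\Pi)$, then $N(\xi)\in N(\cA')$.}
As in the proof of Proposition~\ref{rho.prop}, we may assume
$\xi=\{F(\sqrt{-b}),\lambda\}$ for some $b\in D(q')$, not necessarily the one of
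Step~1. Let $n=N(\xi)$, and fix a decomposition $q'\simeq[b]\perp q_4$. Consider
any expression $q_4\simeq[f_1,\ldots,f_4]$ satisfying~\eqref{eq:diag}, with
$\tau$ and $\pi$ as in~\eqref{eq:pi}. By~\eqref{eq:rho},
\[
  \Pi\simeq\pform n\otimes\bigl([1]\perp\tau\perp-[f_1,f_2,f_3,f_1f_2f_3]\bigr).
\]
Since $n$ is a norm from $F(\sqrt{-b})$, the element $-b$ is a similarity factor
of $\pform n$. In this formula we may thus replace $[1]$ by $[-b]$, and
$f_1f_2f_3$ by $f_4$. We get $\Pi\simeq\pform n\otimes(\tau\perp-q')$, hence
\begin{equation}
  \label{eq:Pi}
  \Pi\simeq-\Pi\simeq q'\perp-n[b]\perp-nq_4\perp-\pform n\otimes\tau.
\end{equation}
By cancellation, the isometry class of $\pform n\otimes\tau$ does not depend on
the chosen expression of $q_4$.

Since $[1]\perp q'$ is a subform of $\Pi$, the sum of the last three terms
of~\eqref{eq:Pi} represents~$1$. Fix such a representation. We may now choose the
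expression of $q_4$ so that the value of $q_4$ occurring in it is $f_4$ or zero.
Then $\qform1\perp n[b,f_4]\perp\pform n\otimes\tau$ is isotropic, hence so is
\[
  \pi\perp n\bigl([b,f_4]\perp-\tau\bigr).
\]
By~\eqref{eq:diag} we have $-\tau\simeq bf_4[f_1,f_2,f_3]$, and clearly
$[b,f_4]\simeq bf_4[f_4,b]$. Therefore
\[
  [b,f_4]\perp-\tau\simeq bf_4\,q'\simeq-f_1f_2f_3\,q'.
\]
The forms $q'$ and $\pi$ are anisotropic, the latter because it divides $\Pi$. It
follows that
\[
  n\in f_1f_2f_3u\cdot D(\pi)\qquad\text{for some $u\in D(q')$.}
\]
The element $f_1f_2f_3u$ is a product of four values of $q'$, so it lies in
$N(\cA')$. Lemma~\ref{simple.lem}(ii), applied to the subform $[f_1,f_2,f_3]$ of
$q'$, gives $D(\pi)\subset N(\cA')$. Thus $n\in N(\cA')$.
\smallbreak

By the two steps, there are $\xi\in\cA(q)$ and $\xi'\in\cA'$ with
$\rho(\xi)=e(\Pi)$ and $N(\xi')=N(\xi)$. Then $\xi-\xi'$ lies in $\ker N$ and
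maps to $e(\Pi)$.
\end{proof}

\section{Applications}

In this section, $G$ is a simply connected group of type $E_7$ over $F$. Suppose
that $G$ has a parabolic subgroup defined by the vertex~$1$ of the Dynkin diagram,
in Bourbaki's numbering, and let $L$ be a Levi subgroup. The derived group of $L$
is $\Spin(A,\sigma)$, where $A$ has degree~$12$ and is Brauer-equivalent to the
Tits algebra of $G$, and $\sigma$ is an orthogonal involution with trivial
discriminant and trivial Clifford invariant. The index of $G$ is $E_{7,1}^{66}$
exactly when $\sigma$ is anisotropic, and every anisotropic $(A,\sigma)$ of this
kind occurs; see~\cite{Ti} and~\cite{GaQ}. When $A$ is split, $\sigma$ is adjoint
to a $12$-dimensional form $q\in I^3F$.

\subsection{The Whitehead group}

The determination of similarity factors in the next proof follows~\cite{PTW}.
Subgroups of type $A_5$ like the one below also play a central role
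in~\cite{GaQ} and~\cite{Ce}.

\begin{thm}
\label{W.thm}
Let $G$ be a simply connected group of index $E_{7,1}^{66}$ with trivial Tits
algebras, and let $\Spin(q)$ be its anisotropic kernel. There are isomorphisms
\[
  W(F,G)\simeq\Spin(q)(F)/R\simeq\cP(q)\subset H^5(F).
\]
\end{thm}

\begin{proof}
By Pfister's theorem~\cite{Pf}, $q\simeq\pform d\otimes\psi$ for some Albert form
$\psi$. The second isomorphism is therefore the case $m=1$ of
Theorem~\ref{main.thm}. We have $W(F,G)=G(F)/R$ by~\cite[Th.~7.2]{Gi}, and
$G(F)/R=L(F)/R$ since the big cell of $G$ is the product of $L$ and an affine
space. It remains to show that $\Spin(q)(F)/R\to L(F)/R$ is bijective.

The connected center of $L$ is the image of the coroot of the highest root. It
meets $\Spin(q)$ in a subgroup $\{1,z\}$ of order~$2$. It has weights $1$, $0$,
$-1$ on the $56$-dimensional representation of $G$, and the spaces of weight
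$\pm1$ are the vector representation of $\Spin(q)$. Hence $z$ maps to
$-1\in\SO(q)$, and
\[
  L=\bigl(\Spin(q)\times\Gm\bigr)/\langle(z,-1)\rangle.
\]
This group acts by similitudes on the space of $q$. The multiplier
$\mu\colon L\to\Gm$ is induced by $(s,t)\mapsto t^2$, and its kernel is
$\Spin(q)$.

The form $q$ is the trace form of a hermitian form $h$ of rank~$6$ over
$F(\sqrt d)$. The inclusion $\SU(h)\subset\SO(q)$ lifts to $\Spin(q)$, and the
lift maps $-1$ to $z$ or to $-z$. Conjugation by a reflection interchanges these
two elements, so we may assume $-1$ maps to $z$. Then $L$ contains
\[
  M=\bigl(\SU(h)\times\Gm\bigr)/\langle(-1,-1)\rangle
   =\{g\in\mathrm{GU}(h)\mid\det g=\mu(g)^3\}.
\]
The kernel $\SU(h)$ of $\mu$ on $M$ is rational~\cite{CM98}, so all its
$F$-points are $R$-trivial. The group $M$ has the following two properties.
\begin{enumerate}
\item[(a)] For $E=F$ or $F(t)$, every similarity factor of $q_E$ lies in
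  $\mu(M(E))$.
\item[(b)] If $g\in M(F(t))$ and $\mu(g)$ is a unit at a rational point, then $g$
  is defined at that point.
\end{enumerate}
For (a), note that $h$ and $q$ have the same similarity factors, by Jacobson's
theorem. If $g$ is a similitude of $h_E$, then $\mu(g)^{-3}\det g$ has norm~$1$,
and we can make it equal to~$1$ by multiplying $g$ by a diagonal isometry.
Property (b) holds because $q$ is anisotropic over $F$: if a vector over $F(t)$
has a pole at a rational point, so does its value under $q$.

Next, we show that every $g\in M(F)$ is $R$-trivial. Let $a=\mu(g)$. Choose a
hermitian plane $h_1$ containing a nonzero vector $x$ and its image $g(x)$. The
trace form of $h_1$ is similar to the norm form of a quaternion algebra $H_1$,
and $a$ is a quotient of two of its values. So $a$ is a reduced norm from $H_1$,
and $ah_1\simeq h_1$. By cancellation, $a$ is a similarity factor of the
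orthogonal complement, where we may repeat the argument. We obtain
$h\simeq h_1\perp h_2\perp h_3$, with associated quaternion algebras $H_1$,
$H_2$, $H_3$, and $a=\Nrd(x_1)=\Nrd(x_2)$ for some $x_1\in H_1$, $x_2\in H_2$.

The group of pairs $(y_1,y_2)\in\mathrm{GL}_1(H_1)\times\mathrm{GL}_1(H_2)$ with
$\Nrd(y_1)=\Nrd(y_2)$ is open in the cone over an isotropic quadric, so it is
rational. Hence there is $a(t)\in F(t)^\times$ with $a(0)=1$ and $a(1)=a$ that is
a reduced norm from both $H_1$ and $H_2$ over $F(t)$. Since $q$ has trivial
Clifford invariant, $[H_1]+[H_2]+[H_3]=0$. Thus $(a(t))\cdot[H_i]=0$ for all $i$,
and $a(t)$ is a similarity factor of $q_{F(t)}$. By (a) and (b), we have
$a(t)=\mu(g(t))$ for some $g(t)\in M(F(t))$ defined at $0$ and $1$. The elements
$g(0)$ and $g^{-1}g(1)$ lie in $\SU(h)(F)$, so $g$ is $R$-trivial in $M$.

By (a) we have $L(F)=\Spin(q)(F)\cdot M(F)$, and surjectivity follows. For
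injectivity, let $s\in\Spin(q)(F)$, and suppose $\ell(t)\in L(F(t))$ satisfies
$\ell(0)=1$ and $\ell(1)=s$. By (a) and (b), there is $g(t)\in M(F(t))$, defined
at $0$ and $1$, with the same multiplier as $\ell(t)$. Then $\ell(t)g(t)^{-1}$ is
a point of $\Spin(q)$ with values $g(0)^{-1}$ and $sg(1)^{-1}$ at $0$ and $1$.
Since $g(0)$ and $g(1)$ lie in $\SU(h)(F)$, the element $s$ is $R$-trivial in
$\Spin(q)$.
\end{proof}

\begin{cor}
With the notation of Theorem~\ref{W.thm}, the group $W(F,G)$ is abelian of
exponent at most~$2$. We have $G(F)=G(F)^+$ if and only if no anisotropic
$5$-fold Pfister form over $F$ has a subform similar to $q$. This condition holds
whenever $H^5(F)=0$, for instance if $F$ has transcendence degree at most~$4$
over an algebraically closed field, or at most~$2$ over a $p$-adic field.\qed
\end{cor}

\begin{ex}
\label{SK1.ex}
Let $D$ be a biquaternion division algebra over a field $k$, with an Albert form
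$\psi$ that represents~$1$. Let $F=k(\!(d)\!)$ and $q=\pform d\otimes\psi$, and
let $G$ be the corresponding group of index $E_{7,1}^{66}$. A $5$-fold Pfister
form containing $q$ is hyperbolic over $F(\sqrt d)$, so it is
$\pform d\otimes\Theta$ for a unique $4$-fold Pfister form $\Theta$ over $k$. By
Springer's theorem on complete fields, $\pform d\otimes\Theta$ contains $q$ if
and only if $\Theta$ contains $\psi$. Therefore
\[
  W(F,G)\simeq\cP(\psi)\simeq\Spin(\psi)(k)/R=SK_1(D).
\]
Take $k=\mathbb C(\!(a)\!)(\!(b)\!)(\!(x)\!)(\!(y)\!)$ and
$D=(a,x)\otimes(b,y)$. Then $\psi$ is similar to a subform of $\pform{a,b,x,y}$,
whose symbol is the only nonzero element of $H^4(k)$. Hence
$W(F,G)\simeq\mathbb Z/2\mathbb Z$, over a field $F$ of cohomological
dimension~$5$.
\end{ex}

\subsection{Rationality}

Theorem~\ref{main.thm} reduces the construction of nontrivial $R$-equivalence
classes to the construction of anisotropic Pfister forms containing $q$. This
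strategy is the one Merkurjev used in~\cite{Me93} for $m=0$.

\begin{prop}
\label{generic.prop}
For every form $q$ as in Theorem~\ref{main.thm}, there is a finitely generated
extension $E$ of $F$ such that $q_E$ is anisotropic and $\Spin(q)(E)/R\neq1$.
\end{prop}

\begin{proof}
Let $k=2^m$, so that $\dim q=6k$. Over $F_0=F(t_1,\ldots,t_{m+4})$, the form $q$
and the $16k$-dimensional form $\Pi=\pform{t_1,\ldots,t_{m+4}}$ are anisotropic.
Define inductively $\varphi_i$ as the anisotropic part of $\Pi\perp-q$ over
$F_i$, and $F_{i+1}=F_i(\varphi_i)$. Stop at the first index $j$ such that
$\dim\varphi_j\leq10k$.

Let $i<j$, and assume $q$ and $\Pi$ are anisotropic over $F_i$. Since
$\dim q\leq8k<\dim\varphi_i$, Hoffmann's separation theorem~\cite{Ho} shows that
$q$ is anisotropic over $F_{i+1}$. Suppose $\Pi$ becomes hyperbolic over
$F_{i+1}$. Then $\varphi_i\perp\chi$ is similar to $\Pi$ over $F_i$, for some form
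$\chi$ of dimension less than $6k$. Over $F_{i+1}$ we get
$q\sim-\varphi_i\sim\chi$, which contradicts the anisotropy of $q$.

Thus $q$ and $\Pi$ are anisotropic over $E=F_j$. The Witt index of
$(\Pi\perp-q)_E$ is at least $6k$, so $q_E$ is a subform of $\Pi_E$. Hence
$e(\Pi)_E$ is a nonzero element of $\cP(q_E)$, and Theorem~\ref{main.thm}
applies.
\end{proof}

\begin{thm}
\label{rat.thm}
Let $G$ be a simply connected group of type $E_7$ over $F$. Assume that one of
the following conditions holds:
\begin{enumerate}
\item[(i)] $G$ has index $E_{7,1}^{66}$;
\item[(ii)] the Tits algebra of $G$ has index at least~$4$.
\end{enumerate}
Then there is a finitely generated extension $E$ of $F$ over which $G$ is
isotropic and $W(E,G)\neq1$. In particular, $G$ is not retract rational.
\end{thm}

\begin{proof}
We first observe that if $A$ has degree~$12$ and index~$4$, every orthogonal
involution $\sigma$ on $A$ with trivial discriminant and trivial Clifford
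invariant is anisotropic. Otherwise, its anisotropic part would be an involution
with the same invariants on a biquaternion division algebra $D$. The two
components of its Clifford algebra are quaternion algebras whose tensor product
is $D$, by~\cite[\S15.B]{KMRT}. One of them is split, a contradiction.

Assume (i), and let $\Spin(A,\sigma)$ be the anisotropic kernel. The involution
$\sigma$ remains anisotropic over the function field $F(A)$ of the
Severi--Brauer variety of $A$. This is known, see~\cite{BQ}, and can be seen as
follows. If $\ind A\leq2$, it is a theorem of Parimala, Sridharan and
Suresh~\cite{PSS}. If $\ind A=4$ and $\sigma_{F(A)}$ is isotropic, then $\sigma$
is isotropic over an extension of odd degree, by Karpenko's theorem~\cite{Ka}.
Such an extension preserves the index, contrary to the observation above. Hence
$G_{F(A)}$ has index $E_{7,1}^{66}$ and trivial Tits algebras, and we conclude by
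Proposition~\ref{generic.prop} and Theorem~\ref{W.thm}.

Assume (ii). Let $B$ be the Tits algebra of $G$, and let $Y$ be the variety of
parabolic subgroups defined by the vertex~$1$. The index reduction formula of
Merkurjev, Panin and Wadsworth~\cite{MPW} gives
$\ind B_{F(Y)}=\gcd(\ind B,4)=4$. By the observation above, $G_{F(Y)}$ has index
$E_{7,1}^{66}$, so we are reduced to case~(i).

Finally, $W(E,G)=G(E)/R$, and this group would be trivial if $G$ were retract
rational.
\end{proof}

\end{document}
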